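\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{prop}{Proposition}
\newtheorem*{glauber}{Glauber Dynamics Conjecture}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\KL}{KL}
\newcommand{\C}{\mathcal C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\tE}{\widetilde{\mathbb E}}
\newcommand{\tVar}{\widetilde{\Var}}
\newcommand{\tCov}{\widetilde{\Cov}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\tD}{\widetilde{\mathcal D}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}

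\title{The Threshold for Randomly Reconfiguring\\ and Counting Correspondence Colourings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an $n$-vertex graph of maximum degree at most $\Delta$, and let $(L,H)$ be a correspondence cover of $G$ with lists of size $k$. If $k\ge\Delta+2$, then the reconfiguration graph $\C_{(L,H)}(G)$ is connected and has linear diameter. We determine asymptotically how large $k$ must be for the Glauber dynamics, the natural random walk on this graph, to mix rapidly. The threshold is $(1+1/e)\Delta$.
Our first main result shows that if $k\ge(1+1/e+\eps)\Delta$ and $\Delta$ is large, then every cover has spectral gap $\Omega_\eps(1/n)$, and its colourings can be approximately counted in polynomial time.
Our second main result shows that if $k\le(1+1/e-\eps)\Delta$ and $k$ is large, then the spectral gap can be exponentially small in $n$, and the number of colourings cannot be efficiently approximated, even within an exponential factor, unless $\mathsf{NP}=\mathsf{RP}$.
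In particular, the conjecture that $\Delta+2$ colours suffice for rapid mixing is false for correspondence colourings.
\end{abstract}

\section{Introduction}

We study what happens when a graph is recoloured at random, one vertex at a time. Our setting is correspondence colouring~\cite{DP}, which includes ordinary colouring and list colouring; definitions are in Section~\ref{defs:sec}. The \emph{reconfiguration graph} $\C_{(L,H)}(G)$ of a cover $(L,H)$ joins two colourings when they differ at exactly one vertex. We can ask three things of this graph, each more demanding than the last. (1) Is it connected? (2) Is its diameter small? (3) Does a random walk on it mix quickly?

The first two questions have the same answer. Lists of size $d(v)+1$ allow frozen colourings. With lists of size $d(v)+2$, Cambie, Cames van Batenburg, and Cranston~\cite{CCC} proved that the diameter is at most $n+2\tau(G)$, where $n$ is the order of $G$ and $\tau(G)$ is its vertex cover number. The exact diameters that they conjectured were recently disproved~\cite{CvB}, but the linear bound settles question (2) up to a constant. Here we take up question (3).

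A step of the \emph{Glauber dynamics} picks a vertex uniformly at random, and gives it a uniformly random colour among those that conflict with none of its neighbours. If this chain mixes rapidly, then we can sample colourings and approximately count them. For ordinary colourings, the following conjecture goes back to work of Jerrum~\cite{Jerrum}.

\begin{glauber}
If $G$ has maximum degree $\Delta$ and $k\ge\Delta+2$, then the Glauber dynamics on the $k$-colourings of $G$ mixes in polynomial time.
\end{glauber}

Jerrum proved this for $k>2\Delta$. Vigoda~\cite{Vigoda} reached $11\Delta/6$, and refinements of his method~\cite{CDMPP,CV} reached $1.809\Delta$. For large $\Delta$, Chen and Liu~\cite{CL} showed that $(1+\eps)\Delta$ colours suffice when the girth is at least 5, and Haqi~\cite{Haqi} showed that $\Delta+5$ colours suffice for line graphs. Very recently, Yang~\cite{Yang} proved rapid mixing above $(1+1/e)\Delta$ for general graphs, using hard-core models hidden in a random colouring. In the other direction, approximate counting is hard for even $k$ with $4\le k<\Delta$~\cite{GSV}.

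As far as we know, the only earlier bound that covers all correspondence colourings is Jerrum's. We include the short argument, since we need it for very long lists.

\begin{prop}\label{easy:prop}
If $G$ has maximum degree at most $\Delta$ and $|L(v)|\ge d(v)+s$ for all $v$, where $s>\Delta$, then the Glauber dynamics has spectral gap at least $(1-\Delta/s)/n$.
\end{prop}

\begin{proof}
Run the chain on all assignments of colours, proper or not. Suppose two assignments differ only at $u$. At a neighbour of $u$, each of the two sets of available colours has size at least $s$ and has at most one colour outside the other set. So we can couple one step to make the expected Hamming distance at most $1-1/n+\Delta/(sn)$. Now apply path coupling~\cite{BD} and~\cite[Theorem~13.1]{LP}.
\end{proof}

Since $\Delta+2$ colours give a small diameter for every cover, one might expect them also to give rapid mixing. They do not, and we find the correct threshold. A cover is \emph{$k$-fold} if all of its lists have size $k$.

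\begin{theorem}\label{fast:thm}
For every $\eps>0$ there are $\Delta_0$ and $K$ with the following property. Let $\Delta\ge\Delta_0$ and $k\ge(1+1/e+\eps)\Delta$. For every $k$-fold cover of an $n$-vertex graph of maximum degree at most $\Delta$, the Glauber dynamics has spectral gap at least $1/(Kn)$. Hence its mixing time is $O_\eps(n^2\log k)$, and there is a fully polynomial randomised approximation scheme for the number of colourings of such covers.
\end{theorem}

Our second result shows that the constant $1+1/e$ cannot be lowered, for this algorithm or, unless $\mathsf{NP}=\mathsf{RP}$, for any other.

\begin{theorem}\label{slow:thm}
For every $\eps>0$ there are $k_0$ and $c>0$ with the following property. Let $k_0\le k\le(1+1/e-\eps)\Delta$, and consider $k$-fold covers of $n$-vertex graphs of maximum degree at most $\Delta$.
(i) For infinitely many $n$, some such cover has a connected reconfiguration graph of diameter at most $3n$, on which the Glauber dynamics has spectral gap at most $e^{-cn}$.
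(ii) Unless $\mathsf{NP}=\mathsf{RP}$, no randomised polynomial-time algorithm approximates the number of colourings of such covers within a factor $e^{cn}$.
\end{theorem}

Together these results give a computational threshold, like the one found by Weitz~\cite{Weitz} and Sly~\cite{Sly} for independent sets. The constant comes from their threshold. A vertex always has at least $k-\Delta$ available colours, so a single colour behaves like a hard-core particle of fugacity at most $1/(k-\Delta)$. The critical fugacity is about $e/\Delta$, and these quantities agree when $k=(1+1/e)\Delta$.

The idea of using the hard-core threshold to bound the mixing of colourings appears in~\cite{Yang}, and for ordinary colourings Theorem~\ref{fast:thm} gives no better constant than Yang's. The difficulty for covers is that there are no colour classes. The cover graph may be a connected expander, and the colours of one list may all lie close together in it. We therefore compare a random colouring with one hard-core model on the entire cover graph. This model can put any number of particles in a list, so the two measures are far apart, but we show that they agree well enough locally.

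Section~\ref{defs:sec} contains definitions and the one mixing theorem that we quote. We prove Theorem~\ref{fast:thm} in Section~\ref{fast:sec} and Theorem~\ref{slow:thm} in Section~\ref{slow:sec}. The two proofs can be read independently.

\section{Definitions, Notation, and the Hard-Core Model}\label{defs:sec}

A \emph{correspondence cover} $(L,H)$ of $G$ consists of disjoint sets $L(v)$, one for each vertex, and a graph $H$ on their union $X$. The edge set of $H$ is the union, over $vw\in E(G)$, of a matching between $L(v)$ and $L(w)$. The matchings need not be perfect. Elements of $X$ are \emph{colours}, and $v_y$ is the vertex whose list contains $y$. The neighbourhoods $N(y)$ and $N[y]$ are taken in $H$. Note that $|N[y]|\le\Delta+1$ and that $N[y]$ meets each list at most once. A \emph{colouring} is an independent set $\sigma$ of $H$ with exactly one colour $\sigma_v$ in each list $L(v)$.

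We consider the following functions of an independent set $I$ of $H$:
\[
\eta_y=\mathbf 1[y\in I],\qquad \omega_y=\mathbf 1[I\cap N(y)=\emptyset],\qquad
a_v=\sum_{y\in L(v)}\omega_y,\qquad S_v=\sum_{y\in L(v)}\eta_y .
\]
Thus $a_v$ counts the colours available at $v$. We write $I+y$ and $I-y$ for $I\cup\{y\}$ and $I\setminus\{y\}$. For a function $\Phi$ on independent sets, let $\nabla_y\Phi(I):=\Phi(I+y)-\Phi(I-y)$ if $\omega_y(I)=1$, and let $\nabla_y\Phi(I):=0$ otherwise.

The symbols $\PP$, $\E$, $\Var$, and $\Cov$ refer to a uniformly random colouring $\sigma$. Let $\E_v$ denote expectation conditional on the colours of all vertices other than $v$. Put
\[
\cL f:=\sum_v(f-\E_vf),\qquad \cE_v(f):=\E(f-\E_vf)^2,\qquad \cE(f):=\sum_v\cE_v(f).
\]
The \emph{Poincar\'e constant} of the cover is the least $K$ such that $\Var f\le K\cE(f)$ for all $f$. The Glauber dynamics has \emph{spectral gap} $1/(Kn)$. By Cauchy--Schwarz, $|\Cov(f,\cL\Phi)|^2\le\cE(f)\cE(\Phi)$. If $\Phi$ is defined on all subsets of colourings, then we set
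\[
\cD(\Phi):=\E\sum_{z\in\sigma}\bigl(\Phi(\sigma)-\Phi(\sigma-z)\bigr)^2=\sum_z\E[\eta_z(\nabla_z\Phi)^2].
\]
Since $\Phi(\sigma-\sigma_v)$ does not depend on $\sigma_v$, we have
\begin{equation}\label{poincare:eq}
\Var\Phi\le K\cE(\Phi)\le K\cD(\Phi).
\end{equation}

Given numbers $\lambda_y\in(0,1)$, the \emph{hard-core model} on $H$ picks an independent set $I$ with probability proportional to $\prod_{y\in I}\lambda_y/(1-\lambda_y)$. The ratio $\lambda_y/(1-\lambda_y)$ is the \emph{fugacity} of $y$. The lists play no role in this model. We mark everything that refers to it with a tilde. If $\varphi$ does not depend on $\eta_y$, then
\begin{equation}\label{hc-insert:eq}
\tE[\eta_y\varphi]=\lambda_y\tE[\omega_y\varphi].
\end{equation}
The analogue of $\cL$ is the self-adjoint operator $\cM\Phi:=\sum_y(\eta_y-\lambda_y)\nabla_y\Phi$. We have
\begin{equation}\label{hc-form:eq}
\tCov(\Phi,\cM\Psi)=\sum_y\lambda_y(1-\lambda_y)\tE[\nabla_y\Phi\,\nabla_y\Psi]
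\qquad\text{and}\qquad
\tD(\Phi)=\sum_y\lambda_y\tE(\nabla_y\Phi)^2 .
\end{equation}

\begin{theorem}[{Chen, Feng, Yin, and Zhang~\cite[Theorem~1.3]{CFYZ}}]\label{cfyz:thm}
For each $\delta\in(0,1)$ there is $C$ with the following property. On every $N$-vertex graph of maximum degree $D\ge3$, the Glauber dynamics for the hard-core model with uniform fugacity $\lambda\le(1-\delta)(D-1)^{D-1}/(D-2)^D$ has spectral gap at least $1/(CN)$.
\end{theorem}

We need to allow unequal fugacities.

\begin{lem}\label{hc:lem}
If all $\lambda_y$ are rational and $\sum_{z\in N[y]}\lambda_z/(1-\lambda_z)\le(1-\delta)e$ for all $y$, then $\tVar\Phi\le C\tD(\Phi)$ for all $\Phi$, with $C$ as in Theorem~\ref{cfyz:thm}.
\end{lem}

\begin{proof}
Write $\lambda_y/(1-\lambda_y)=m_y\lambda$ with integers $m_y\ge4$. Replace each $y$ by a clique of $m_y$ twins, each of fugacity $\lambda$. The set of occupied cliques has the original distribution. The new maximum degree $D$ satisfies $\lambda\le(1-\delta)e/D$, and $e/D<(D-1)^{D-1}/(D-2)^D$. So Theorem~\ref{cfyz:thm} applies, and it bounds $\tVar\Phi$ by $C$ times the sum of the expected conditional variances at the twins. The twins of $y$ contribute at most $m_y\lambda\,\tE[(1-\eta_y)(\nabla_y\Phi)^2]=\lambda_y\tE(\nabla_y\Phi)^2$ to this sum.
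\end{proof}

\section{Proving the Main Result for Long Lists}\label{fast:sec}

In this section we prove Theorem~\ref{fast:thm}. Fix $\eps\in(0,1)$, let $\Delta$ be large, and let $s:=(1/e+\eps)\Delta$. A cover is \emph{admissible} if $G$ has maximum degree at most $\Delta$ and
\[
d(v)+s\le|L(v)|\le3\Delta\qquad\text{for all }v .
\]
Conditioning on $\sigma_v=y$ amounts to deleting $v$ and the colours in $N(y)$, and this keeps the cover admissible. The letters $C$ and $c$ denote positive constants that depend only on $\eps$; their values may change from line to line.

For an admissible cover, we always take the hard-core model with
\[
\lambda_y=\lambda_v:=1/\E a_v\qquad\text{for all }y\in L(v).
\]
Since $s\le a_v\le3\Delta$, we have $1/(3\Delta)\le\lambda_y\le1/s$. Also $(\Delta+1)/(s-1)$ is bounded away from $e$, and is smaller than $e$. So Lemma~\ref{hc:lem} gives
\begin{equation}\label{hc-gap:eq}
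\tVar\Phi\le C\tD(\Phi).
\end{equation}

A set of colours is \emph{$r$-small} if it lies in a union of $r$ sets of the form $N[x]$. Such a set has at most $r(\Delta+1)$ colours, and at most $r$ in each list.

\begin{obs}\label{basic:obs}
Let $D$ be $r$-small, with $r\le s/2$. Under both measures, each colour $y\notin D$ is used with probability at most $2/s$, conditional on $D$ being unused. Hence $D$ is unused with probability at least $e^{-Cr}$. Also $c/\Delta\le\PP(y\in\sigma)\le1/s$.
\end{obs}

\begin{proof}
For colourings, condition on all vertices but $v_y$; at least $s-r$ choices remain for $v_y$. For the hard-core model, use~\eqref{hc-insert:eq}. The second statement follows by excluding the colours of $D$ one at a time. For the third, note that $\PP(y\in\sigma)=\E[\omega_y/a_{v_y}]$.
\end{proof}

\subsection{A Minimal Counterexample}

Our first lemma says that a smallest counterexample only just fails, and that its slowest function correlates with the colours of single vertices. Conditioning on one vertex in this way is in the spirit of the martingale method of Lu and Yau~\cite{LY}.

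\begin{lem}\label{minimal:lem}
Fix $K^*\ge1$. If some admissible cover has Poincar\'e constant larger than $K^*$, then some admissible cover has Poincar\'e constant $K$ with $K^*<K\le CK^*$, and has a function $f$ with
\[
\Var f=1,\qquad \cE(f)=1/K,\qquad \sum_v\Var\E[f\mid\sigma_v]\ge1 .
\]
\end{lem}

\begin{proof}
Choose an admissible cover with $K>K^*$ and as few vertices as possible. Fix a vertex $v$ and a function $f$, and let $h:=\E[f\mid\sigma_v]$. By minimality,
\begin{equation}\label{pin:eq}
\E(f-h)^2\le K^*\bigl(\cE(f)-\cE_v(f)\bigr).
\end{equation}
View $h$ as a function on $L(v)$. By Observation~\ref{basic:obs},
\[
\cE_v(h)=\frac12\sum_{x,y\in L(v)}\E\Bigl[\frac{\omega_x\omega_y}{a_v^2}\Bigr](h(x)-h(y))^2
\ge\frac c{\Delta^2}\sum_{x,y\in L(v)}(h(x)-h(y))^2\ge c\Var h .
\]
Also $\cE_v(h)\le2\cE_v(f)+2\E(f-h)^2$. Thus $\Var f=\Var h+\E(f-h)^2\le CK^*\cE(f)$, and so $K\le CK^*$.

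Now choose $f$ with $\Var f=1$ and $\cE(f)=1/K$. By~\eqref{pin:eq}, we have $\Var h\ge1-K(\cE(f)-\cE_v(f))=K\cE_v(f)$. Summing over $v$ finishes the proof.
\end{proof}

So we may assume a weak Poincar\'e inequality while we prove a strong one. Fix a constant $\bar K$, and from now on consider only admissible covers with $K\le\bar K$. We write $o(1)$ for a quantity that tends to $0$ as $\Delta\to\infty$, uniformly over these covers and over all vertices, colours, sets, and functions involved. The rate may depend on $\eps$, on $\bar K$, and on parameters that we declare fixed. The constants $C$ and $c$ still depend only on $\eps$.

\subsection{Comparing the Two Measures Locally}

Let $\zeta_v:=1-\E a_v/a_v$, so that $1/a_v=\lambda_v(1-\zeta_v)$. Deleting a colour $z$ from $\sigma$ changes $a_v$ by at most $1$ and $\zeta_v$ by at most $C/\Delta$. It changes neither unless $v_z$ is adjacent to $v$. Hence $\cD(a_v)\le\Delta$, and~\eqref{poincare:eq} gives
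\begin{equation}\label{zeta:eq}
\E\zeta_v^2\le C\bar K/\Delta .
\end{equation}

The next proof uses Weitz's telescoping recursion~\cite{Weitz} with the standard square-root change of variables; see~\cite{MP} for a close relative.

\begin{lem}\label{local:lem}
Fix $r$. If $D$ is $r$-small, $\varphi$ is a function of $I\cap D$ with $|\varphi|\le1$, and $y\in X$, then
\[
\E\varphi=\tE\varphi+o(1)\qquad\text{and}\qquad\E[\eta_y\varphi]=\tE[\eta_y\varphi]+o(1/\Delta).
\]
\end{lem}

\begin{proof}
First suppose that $y\notin D$, and let $v:=v_y$ and $\varphi':=\varphi(\sigma\setminus L(v))$. We have $\eta_y\varphi=\eta_y\varphi'$, and $\PP(\varphi\ne\varphi')\le r/s$. So~\eqref{zeta:eq} gives an approximate form of~\eqref{hc-insert:eq}:
\begin{equation}\label{insert:eq}
\E[\eta_y\varphi]=\lambda_y\E[(1-\zeta_v)\omega_y\varphi']=\lambda_y\E[\omega_y\varphi]+o(1/\Delta).
\end{equation}

Next we compare the probabilities that $D$ is unused. For $y\notin D$, let $u(y,D):=\PP(y\in\sigma\mid\sigma\cap D=\emptyset)/\lambda_y$, and define $\tilde u(y,D)$ analogously. List $N(y)\setminus D$ as $z_1,z_2,\ldots$, and let $D_i:=D\cup\{z_1,\ldots,z_{i-1}\}$. Each $D_i$ is $(r+1)$-small. By~\eqref{insert:eq} and Observation~\ref{basic:obs},
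\[
u(y,D)=\prod_i\bigl(1-\lambda_{z_i}u(z_i,D_i)\bigr)+o(1)=\exp\Bigl(-\sum_i\lambda_{z_i}u(z_i,D_i)\Bigr)+o(1).
\]
The same holds for $\tilde u$. Consider the map $(t_i)\mapsto e^{-Y/2}$, where $Y=\sum_i\lambda_{z_i}t_i^2$ and all $t_i\ge0$. Its gradient has $\ell_1$-norm
\[
e^{-Y/2}\sum_i\lambda_{z_i}t_i\le\Bigl(Ye^{-Y}\sum_i\lambda_{z_i}\Bigr)^{1/2}\le\Bigl(\frac{\Delta}{es}\Bigr)^{1/2}=:\kappa<1 .
\]
Let $e_r$ be the upper limit, as $\Delta\to\infty$, of the largest value of $|u(y,D)^{1/2}-\tilde u(y,D)^{1/2}|$ over all our covers, all $r$-small $D$, and all $y\notin D$. We have just shown that $e_r\le\kappa e_{r+1}$. By Observation~\ref{basic:obs}, we have $e_r\le C$ for all $r$. So $e_r=0$ for all $r$. The probability that $D$ is unused is a product of $|D|$ factors $1-\lambda u$ under one measure, and of the corresponding factors $1-\lambda\tilde u$ under the other. Hence these two probabilities differ by $o(1)$.

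For arbitrary $y$, let $\varphi_y(I):=\varphi(I+y)$ if $\omega_y(I)=1$, and let $\varphi_y(I):=0$ otherwise. This is a function of $I\cap D'$, where $D':=(D\cup N(y))-y$ is $(r+1)$-small. By~\eqref{hc-insert:eq} and~\eqref{insert:eq},
\begin{equation}\label{reduce:eq}
\E[\eta_y\varphi]-\tE[\eta_y\varphi]=\lambda_y(\E\varphi_y-\tE\varphi_y)+o(1/\Delta).
\end{equation}
So the second assertion of the lemma follows from the first.

We prove the first assertion for functions $\varphi$ that vanish unless $|I\cap D|=j$, by induction on $j$, for all $r$ at once. We handled $j=0$ above. If $j\ge1$, then $\varphi=\frac1j\sum_{y\in D}\eta_y\varphi$, and each $\varphi_y$ with $y\in D$ vanishes unless $|I\cap D'|=j-1$. So~\eqref{reduce:eq} gives the induction step. Finally, $|I\cap D|$ has mean at most $Cr$ under both measures. By Markov's inequality, the values $j>j_0$ contribute at most $Cr/j_0$, and $j_0$ is arbitrary.
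\end{proof}

\subsection{Local Functions}

For $g:X\to\mathbb R$, let $\|g\|^2:=\frac1\Delta\sum_xg_x^2$. In this subsection we fix $g$ with $\|g\|\le1$, and let
\[
F:=\sum_xg_x\eta_x\qquad\text{and}\qquad F_1:=\sum_x\lambda_xg_x\omega_x .
\]
Note that $\cM F=F-F_1$. We will approximately solve $\cM\Psi=F$, and then show that $\Psi$ nearly solves $\cL\Psi=F$. This is a version of Stein's method, which has been used to compare Gibbs measures in~\cite{BN,RR}. The following definition records what we need to know about $\Psi$.

\begin{defi}\label{local:def}
A function $\Phi$ on independent sets is \emph{$B$-local} if, for every $y$,
\[
\nabla_y\Phi=\sum_{t:\,y_t=y}w_t\,g_{x_t}\,\varphi_t .
\]
Here each \emph{term} $t$ has a weight $w_t\ge0$, colours $x_t$ and $y_t$, an integer $r_t\ge1$, an $r_t$-small set $D_t$, and a function $\varphi_t$ of $I\cap D_t$ with $|\varphi_t|\le1$. We require, for all colours $x,y,z$ and vertices $v$, that
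\[
\text{\rm(a)}\sum_{t:\,x_t=x}w_tr_t^2\le B,\quad
\text{\rm(b)}\sum_{t:\,y_t=y}w_t\le B,\quad
\text{\rm(c)}\sum_{t:\,z\in D_t}w_t\le B\Delta,\quad
\text{\rm(d)}\sum_{t:\,z\in D_t,\ y_t\in L(v)}w_t\le B .
\]
The sums over $t$ may be integrals.
\end{defi}

Condition (d) is the one that uses the matchings in a cover. It says that no single list is important. Let $P_u:=e^{-u\cM}$.

\begin{lem}\label{semigroup:lem}
For each $T>0$ there is $B$, depending only on $T$, such that $P_TF_1$ and $F+\int_0^TP_uF_1\,du$ are $B$-local.
\end{lem}

\begin{proof}
The function $F$ is $2$-local: for each $y$ take one term, with $x_t=y_t=y$, $w_t=r_t=1$, $D_t=N[y]$, and $\varphi_t=\omega_y$. So it suffices to treat $P_uF_1$, uniformly for $u\le T$.

Write $-\cM=\cM_0+\sum_y\lambda_y(A_y-\mathrm{id})$. Here $\cM_0$ generates the process that deletes each $y$ at rate $1-\lambda_y$, and $A_y\varphi(I)$ equals $\varphi(I+y)$ if $\omega_y(I)=1$ and equals $\varphi(I)$ otherwise.

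For each $x$, we run a random process, with law $\mathbf P_x$. Its state is a sequence $(x_1,\ldots,x_r)$ of colours and blanks, together with a function $\varphi$ of $I\cap D$, where $D:=\bigcup_iN[x_i]$ and $|\varphi|\le1$. The neighbourhood of a blank is empty. Let $m_y$ be the number of $i$ with $y\in N[x_i]$. We start with $r=1$, $x_1=x$, and $\varphi=\omega_x$. Between jumps, $\varphi$ evolves by $\dot\varphi=\cM_0\varphi$. Each entry $x_i$ produces a new entry at rate $3$. The new entry equals each $y\in N[x_i]$ with probability $1/(\Delta+1)$, and otherwise is blank. If it equals $y$, then we replace $\varphi$ by $A_y\varphi$ with probability $\lambda_y(\Delta+1)/(3m_y)\le1$, where $m_y$ is computed before the jump. All these operations preserve the stated properties of $\varphi$.

Each $A_y$ with $y\in D$ is applied at rate $\lambda_y$, and $A_y\varphi=\varphi$ if $y\notin D$. Thus $\frac d{du}\mathbf E_x\varphi=-\cM\mathbf E_x\varphi$. So at time $u$ we have $\mathbf E_x\varphi=P_u\omega_x$.

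The family tree of the entries is a Yule process of rate $3$, whose law does not depend on $x$. In particular, each moment of $r$ is bounded in terms of $T$. Given the tree, $x_i$ is reached from $x$ by a fixed number of steps of a symmetric substochastic matrix. Hence
\begin{equation}\label{transport:eq}
\sum_x\mathbf P_x(x_i=y\mid\text{tree})\le1\qquad\text{for all }i\text{ and }y .
\end{equation}

Note that $\nabla_y\varphi=0$ unless $y\in D$. For each $x$, each outcome at time $u$, each $i\le r$, and each $y\in N[x_i]$, create a term with
\[
x_t=x,\quad y_t=y,\quad \varphi_t=\nabla_y\varphi/(2m_y),\quad D_t=D\cup N[y],\quad r_t=r+1 .
\]
Its weight is $2\lambda_x\le6/(\Delta+1)$ times the probability of the outcome. These terms represent the gradient of $P_uF_1$.

The sum in (a) is at most $6\mathbf E(r+1)^3$. By~\eqref{transport:eq}, the sum in (b) is at most $6\mathbf Er$, and $\sum_x\mathbf P_x(z\in D\mid\text{tree})\le r(\Delta+1)$. An outcome yields at most $r(\Delta+1)$ terms, and at most $r$ of them have $y_t\in L(v)$. So the terms with $z\in D$ contribute at most $6(\Delta+1)\mathbf Er^2$ to (c) and at most $6\mathbf Er^2$ to (d). The other terms with $z\in D_t$ have $y_t\in N[z]$. This leaves at most $\Delta+1$ choices of $y_t$ in (c) and at most one in (d), so we finish by (b).
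\end{proof}

The next lemma is the heart of the proof. It shows that $\cL$ and $\cM$ act on local functions in nearly the same way, apart from one explicit error for each list.

\begin{lem}\label{compare:lem}
Fix $B$. If $\Phi$ is $B$-local, then
\begin{enumerate}
\item[(i)] $\cD(\Phi)=\tD(\Phi)+o(1)$, and
\item[(ii)] $\Var(\cL\Phi-\cM\Phi)\le C\bar K\sum_v\tCov(S_v,\cM\Phi)^2+o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $g_t:=g_{x_t}$ and $v_t:=v_{y_t}$. By (a),
\begin{equation}\label{mass:eq}
\sum_tw_tr_t^2g_t^2\le B\Delta\qquad\text{and}\qquad\sum_z\sum_{t:\,z\in D_t}w_tg_t^2\le2B\Delta^2 .
\end{equation}
We will twice use the following remark. If an error is uniformly bounded, and is $o(1)$ for each fixed $r$, then it is at most $o(1)\,r$ uniformly in $r\ge1$.

By this remark and Lemma~\ref{local:lem}, the two expectations of $\eta_y\varphi_t\varphi_{t'}$ differ by at most $o(1)r_tr_{t'}/\Delta$. So Cauchy--Schwarz, (b), and~\eqref{mass:eq} give
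\[
|\cD(\Phi)-\tD(\Phi)|\le\frac{o(1)}\Delta\sum_y\Bigl(\sum_{t:\,y_t=y}w_tr_t|g_t|\Bigr)^2=o(1).
\]
This proves (i).

For (ii), define functions on subsets $I$ of colourings by
\[
b_v(I):=\lambda_v\sum_{y\in L(v)}\nabla_y\Phi(I\setminus L(v)),\qquad
Z:=\sum_v\zeta_vb_v,\qquad
R(I):=\sum_y\lambda_y\bigl(\nabla_y\Phi(I)-\nabla_y\Phi(I\setminus L(v_y))\bigr).
\]
At a colouring $\sigma$, we have $\Phi-\E_v\Phi=\nabla_{\sigma_v}\Phi-(1-\zeta_v)b_v$. Also $\cM\Phi=\sum_v\nabla_{\sigma_v}\Phi-\sum_vb_v-R$. Hence
\[
\cL\Phi-\cM\Phi=Z+R .
\]
By~\eqref{poincare:eq}, part (ii) follows from the three claims below. In the first two, we use that
\[
|b_v(\sigma)-b_v(\sigma-z)|\le\beta(v,z):=\frac2s\sum_{t:\,v_t=v,\ z\in D_t}w_t|g_t| .
\]

\begin{claim}
$\sum_v\E b_v^2\le C\sum_v\tCov(S_v,\cM\Phi)^2+o(1)$.
\end{claim}
\begin{proof}
By Cauchy--Schwarz, (d), and~\eqref{mass:eq},
\[
\sum_v\Var b_v\le\frac{\bar K}s\sum_{v,z}\beta(v,z)^2\le\frac{4\bar KB}{s^3}\sum_z\sum_{t:\,z\in D_t}w_tg_t^2=o(1).
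\]
Let $\tilde b_v:=\lambda_v\sum_{y\in L(v)}\tE\nabla_y\Phi$. By~\eqref{hc-form:eq}, we have $(1-\lambda_v)\tilde b_v=\tCov(S_v,\cM\Phi)$. The probability that $\sigma_v\in D_t$ is at most $r_t/s$. So Lemma~\ref{local:lem} and our remark give $|\E\varphi_t(\sigma\setminus L(v))-\tE\varphi_t|\le o(1)r_t$. By (b), the terms with $v_t=v$ have total weight at most $3\Delta B$. Therefore
\[
\sum_v(\E b_v-\tilde b_v)^2\le\frac{o(1)}{s^2}\cdot3\Delta B\sum_tw_tr_t^2g_t^2=o(1).\qedhere
\]
\end{proof}

\begin{claim}
$\cD(Z)\le C\sum_v\E b_v^2+o(1)$.
\end{claim}
\begin{proof}
For $z\in\sigma$, we have
\[
|Z(\sigma)-Z(\sigma-z)|\le\frac C\Delta\sum_{v:\,vv_z\in E(G)}|b_v(\sigma)|+\sum_v|\zeta_v(\sigma-z)|\,\beta(v,z).
\]
The squares of the first expression, summed over $z\in\sigma$, total at most $C\sum_vb_v(\sigma)^2$. The square of the second is at most
\[
\frac4{s^2}\Bigl(\sum_{t:\,z\in D_t}w_t\,\zeta_{v_t}(\sigma-z)^2\Bigr)\Bigl(\sum_{t:\,z\in D_t}w_tg_t^2\Bigr).
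\]
Conditioning on all vertices but $v_z$ and using~\eqref{zeta:eq}, we get
\[
\E[\eta_z\,\zeta_v(\sigma-z)^2]\le\frac1s\,\E\,\zeta_v(\sigma\setminus L(v_z))^2\le C\bar K/\Delta^2 .
\]
So, by (c) and~\eqref{mass:eq}, the second expression contributes at most $C\bar KB^2/\Delta$ to $\cD(Z)$.
\end{proof}

\begin{claim}
$\cD(R)=o(1)$.
\end{claim}
\begin{proof}
Let $J_t$ be the indicator that $\sigma$ meets $D_t\cap L(v_t)$. If $J_t=0$, then term $t$ contributes nothing to $R(\sigma)$ or to $R(\sigma-z)$. So, using (c),
\[
\bigl(R(\sigma)-R(\sigma-z)\bigr)^2\le\Bigl(\frac4s\sum_{t:\,z\in D_t}w_t|g_t|J_t\Bigr)^2\le\frac{CB}\Delta\sum_{t:\,z\in D_t}w_tg_t^2J_t .
\]
Two given colours are both used with probability at most $1/s^2$. Hence
\[
\E\bigl[J_t\,|\sigma\cap D_t|\bigr]\le r_t\Bigl(\frac1s+\frac{r_t(\Delta+1)}{s^2}\Bigr)\le\frac{Cr_t^2}\Delta .
\]
Summing over $z\in\sigma$ and using~\eqref{mass:eq} gives $\cD(R)\le CB^2/\Delta$.
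\end{proof}

This completes the proof of the lemma.
\end{proof}

\subsection{Finishing the Proof}

Every $S_v$ equals $1$ on colourings, so we may add any combination of the $S_v$ to $F$. This freedom lets us remove the error in Lemma~\ref{compare:lem}(ii).

\begin{lem}\label{linear:lem}
Fix $\delta>0$. If $\Delta$ is large in terms of $\eps$, $\bar K$, and $\delta$, then for all $g$, and all $f$ with $\Var f=1$,
\[
\Bigl|\Cov\Bigl(f,\sum_xg_x\eta_x\Bigr)\Bigr|\le\bigl(C\sqrt{\cE(f)}+\delta\bigr)\|g\| .
\]
\end{lem}

\begin{proof}
Define $F$ and $F_1$ from $g$ as before. By~\eqref{hc-form:eq} and Observation~\ref{basic:obs}, we have $c\|g\|^2\le\tD(F)\le C\|g\|^2$. Since $|\nabla_yF_1|\le\frac1s\sum_{x\in N(y)}|g_x|$, we also have $\tD(F_1)\le C\|g\|^2$.

Choose reals $m_v$ so that $F':=F-\sum_vm_vS_v$ has minimum hard-core variance, and write $F'=\sum_xg'_x\eta_x$. Then $\tCov(S_v,F')=0$ for all $v$. Applying~\eqref{hc-gap:eq} to $F$ and to $\cM F'=F'-F_1'$ gives
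\[
c\|g'\|^2\le\tCov(F',\cM F')\le\bigl(\tVar F\cdot\tVar\cM F'\bigr)^{1/2}\le C\|g\|\,\|g'\| .
\]
So $\|g'\|\le C\|g\|$, and $F-F'$ is constant on colourings. After replacing $g$ by $g'$, rescaling, and decreasing $\delta$, we may therefore assume that $\|g\|=1$ and that $\tCov(S_v,F)=0$ for all $v$.

Fix $T$, and let
\[
U:=P_TF_1\qquad\text{and}\qquad\Psi:=F+\int_0^TP_uF_1\,du .
\]
Then $\cM\Psi=F-U$. By~\eqref{hc-form:eq}, \eqref{hc-gap:eq}, and the spectral theorem, $\tD(P_uF_1)\le Ce^{-cu}$. Thus $\tD(U)\le Ce^{-cT}$ and $\tD(\Psi)\le C$. Note that these constants do not depend on $T$. By Lemmas~\ref{semigroup:lem} and~\ref{compare:lem}(i),
\[
\cE(\Psi)\le\cD(\Psi)\le C+o(1)\qquad\text{and}\qquad\Var U\le\bar K\cD(U)\le C\bar Ke^{-cT}+o(1).
\]
For all reals $m_v$, inequality~\eqref{hc-gap:eq} gives $\tVar(\sum_vm_vS_v)\le C\sum_vm_v^2$. By duality,
\[
\sum_v\tCov(S_v,\cM\Psi)^2=\sum_v\tCov(S_v,U)^2\le C\,\tVar U\le Ce^{-cT}.
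\]
So Lemma~\ref{compare:lem}(ii) gives $\Var(\cL\Psi-\cM\Psi)\le C\bar Ke^{-cT}+o(1)$. On colourings, $F=\cL\Psi-(\cL\Psi-\cM\Psi)+U$. Hence
\[
|\Cov(f,F)|\le\bigl(C+o(1)\bigr)\sqrt{\cE(f)}+\bigl(C\bar Ke^{-cT}\bigr)^{1/2}+o(1).
\]
Now choose $T$ large, and then $\Delta$ large.
\end{proof}

We can now prove Theorem~\ref{fast:thm}, which we restate in a form that allows unequal lists.

\begin{theorem}\label{fast-lists:thm}
For every $\eps\in(0,1)$ there are $\Delta_0$ and $K^*$ with the following property. If $G$ has maximum degree at most $\Delta$, where $\Delta\ge\Delta_0$, and $d(v)+(1/e+\eps)\Delta\le|L(v)|\le3\Delta$ for all $v$, then $(L,H)$ has Poincar\'e constant at most $K^*$.
\end{theorem}

\begin{proof}
Let $C_1\ge1$ be the constant in Lemma~\ref{linear:lem}. By Observation~\ref{basic:obs}, there is $C_2\ge1$ such that $\PP(y\in\sigma)\ge1/(C_2^2\Delta)$ for all $y$. Neither constant depends on $\bar K$. Let $K^*:=(4C_1C_2)^2$ and $\delta:=1/(4C_2)$. Let $\bar K$ be the upper bound on $K$ in Lemma~\ref{minimal:lem}, and take $\Delta_0$ large enough for Lemma~\ref{linear:lem}.

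Suppose the theorem is false, and take the cover and the function $f$ given by Lemma~\ref{minimal:lem}. Let $g_y:=\E[f\mid y\in\sigma]-\E f$, and let
\[
W:=\sum_v\Var\E[f\mid\sigma_v]=\sum_y\PP(y\in\sigma)\,g_y^2=\Cov\Bigl(f,\sum_yg_y\eta_y\Bigr).
\]
We have $W\ge1$ and $\|g\|\le C_2\sqrt W$. But Lemma~\ref{linear:lem} gives $W\le(C_1/\sqrt{K^*}+\delta)C_2\sqrt W=\frac12\sqrt W$, a contradiction.
\end{proof}

The spectral gap in Theorem~\ref{fast:thm} follows from Theorem~\ref{fast-lists:thm} when $k\le3\Delta$, and from Proposition~\ref{easy:prop} when $k>3\Delta$. The transition matrix is positive semidefinite and there are at most $k^n$ colourings, so the mixing time is $O_\eps(n^2\log k)$; see~\cite[Theorem~12.4]{LP}. The hypotheses of both results are preserved when we fix the colour of a vertex. So the standard reduction from counting to sampling~\cite{JVV} gives the approximation scheme.

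\section{Proving the Main Result for Short Lists}\label{slow:sec}

In this section we prove Theorem~\ref{slow:thm}. The graph consists of large cliques that are weakly joined. Most colours act as ordinary colours, and their purpose is to make the cliques crowded. The remaining colours are matched so that they form a bipartite hard-core model inside each clique. This gives each clique two phases. We use such phases to build bottlenecks as in~\cite{DFJ,MWW}, and to encode cuts as in~\cite{Sly,SlySun}.

We may assume that $\eps<1/4$. Define $\Lambda>e$ by $1/\Lambda=1/e-\eps/2$. For $x,\alpha,\beta\ge0$, let
\[
h(x):=x\bigl(1+\log(\Lambda/x)\bigr)\qquad\text{and}\qquad\psi(\alpha,\beta):=h(\alpha)+h(\beta)-\alpha\beta ,
\]
with $h(0):=0$. Let $\psi^*$ be the maximum of $\psi$.

\begin{lem}\label{phases:lem}
The function $\psi$ has exactly two maximisers, $p^+=(a,b)$ and $p^-=(b,a)$, where $a>b>0$.
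\end{lem}

\begin{proof}
We have $\psi\to-\infty$ at infinity, and $h'(x)\to\infty$ as $x\to0$. So maximisers exist and are interior. They satisfy $\alpha=\Lambda e^{-\beta}$ and $\beta=\Lambda e^{-\alpha}$. Thus both coordinates solve $\log x+\Lambda e^{-x}=\log\Lambda$. The derivative of the left side vanishes at most twice, so there are at most three solutions. One is the number $x_0>1$ with $x_0e^{x_0}=\Lambda$. If one coordinate of a maximiser is $x_0$, or if the two coordinates are equal, then the maximiser is $(x_0,x_0)$. But at this point the second derivative in direction $(1,-1)$ is $2-2/x_0>0$. So the coordinates of a maximiser are the other two solutions.
\end{proof}

\subsection{The Construction}

We will choose small constants $\theta$ and $\rho$, with $1/\theta$ an integer, and then take $k$ large. Let $r:=\lfloor\rho k\rfloor$. Let $q$ be the largest multiple of $1/\theta$ that is at most $(k-2r)\Lambda/(1+\Lambda)$, and let $s:=k-2r-q$. Then $q/s\le\Lambda$, and $q/s\to\Lambda$ as $k\to\infty$. In this section, $o(1)$ refers to $k\to\infty$, and $C$ depends only on $\eps$.

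Let $\Gamma$ be a cubic graph with vertex set $[N]$. For each $i\in[N]$, take a clique $Q_i$ of order $q$ and a subset $P_i\subseteq Q_i$ of size $\theta q$, called its \emph{port}. Form $G$ by joining $P_i$ completely to $P_j$ for each $ij\in E(\Gamma)$. So $n=qN$. If $\theta$ is small, then the maximum degree of $G$ is at most
\[
(1+3\theta)q\le\frac{k}{1+1/e-\eps}\le\min\{\Delta,k-2\}.
\]
By~\cite[Theorem~1(ii)]{CCC}, every $k$-fold cover of $G$ has a connected reconfiguration graph of diameter at most $3n$.

Each vertex $v$ gets $q+s$ \emph{plain} colours, and $2r$ \emph{signed} colours $(v,c,\pm)$ with $c\in[r]$. Orient each edge $uv$ arbitrarily, and choose independent uniformly random permutations $\pi_{uv}$ of $[r]$.
\begin{itemize}
\item If $uv$ lies in a clique, then match the plain colours by the identity, and match $(u,c,\pm)$ with $(v,\pi_{uv}(c),\mp)$.
\item If $uv$ joins two ports, then leave the plain colours unmatched, and match $(u,c,\pm)$ with $(v,\pi_{uv}(c),\pm)$.
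\end{itemize}
We write $\mathbf E$ for expectation over the permutations. Reversing all signs is an automorphism of the cover.

A \emph{pattern} is a conflict-free assignment of signed colours to some of the vertices. If it colours $j$ vertices of $Q_i$, then we can complete $Q_i$ with plain colours in $(q+s)!/(s+j)!$ ways. Let $w(j):=s!/(s+j)!$, and note that
\begin{equation}\label{weight:eq}
s^{-j}e^{-j^2/s}\le w(j)\le s^{-j}.
\end{equation}
The \emph{weight} of a pattern that colours $j_i$ vertices in each $Q_i$ is $\prod_iw(j_i)$. If $Z$ is the total weight of all patterns, then the cover has exactly $((q+s)!/s!)^NZ$ colourings.

Suppose a pattern has $\theta r\alpha_i'$ positive and $\theta r\beta_i'$ negative vertices in $P_i$. We call $\chi\in\{+,-\}^N$ \emph{compatible} with the pattern if $\chi_i(\alpha_i'-\beta_i')\ge0$ for all $i$. Let $u(\chi)$ be the number of edges $ij\in E(\Gamma)$ with $\chi_i=\chi_j$, and let
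\[
\Theta(\chi):=N\psi^*-\theta^2\sum_{ij\in E(\Gamma)}\langle p^{\chi_i},p^{\chi_j}\rangle
=N\psi^*-\theta^2\bigl(3abN+(a-b)^2u(\chi)\bigr).
\]
The next two lemmas give matching bounds on $Z$. Fix $\delta>0$, and let $E:=\delta\theta^2rN$.

\begin{lem}\label{upper:lem}
If $\theta$ is small in terms of $\eps$ and $\delta$, and $k$ is large, then the following holds for every $\Gamma$ and every nonempty $\mathcal X\subseteq\{+,-\}^N$. The expected total weight of the patterns compatible with some member of $\mathcal X$ is at most $\exp(r\max_{\mathcal X}\Theta+E)$.
\end{lem}

\begin{proof}
Group the assignments by the numbers of positive and negative vertices in each $P_i$ and each $Q_i\setminus P_i$. There are at most $(q+1)^{4N}=e^{o(rN)}$ groups. Fix a group that is compatible with $\chi\in\mathcal X$. Say that it has $(1-\theta)r\alpha_i''$ positive vertices in $Q_i\setminus P_i$, and let $\alpha_i:=\theta\alpha_i'+(1-\theta)\alpha_i''$. Define $\beta_i''$ and $\beta_i$ similarly, and let $p_i:=(\alpha_i',\beta_i')$.

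Consider a set of $\gamma q$ vertices, and let $j=\gamma rx$. The number of ways to give colours of one sign to $j$ of these vertices, multiplied by $s^{-j}$, is at most $(\gamma\Lambda r)^j/j!\le e^{\gamma rh(x)}$. Each edge whose ends have signs that can conflict does so with probability $1/r$, independently. So, by~\eqref{weight:eq}, the group has expected weight at most $e^{r\Xi}$, where
\[
\Xi:=\sum_i\Xi_i-\theta^2\sum_{ij\in E(\Gamma)}\langle p_i,p_j\rangle
\]
and $\Xi_i:=\theta\bigl(h(\alpha_i')+h(\beta_i')\bigr)+(1-\theta)\bigl(h(\alpha_i'')+h(\beta_i'')\bigr)-\alpha_i\beta_i$.

Let $\KL(x|y):=x\log(x/y)-x+y\ge0$. Since $h(x)=h(y)+h'(y)(x-y)-\KL(x|y)$, we have
\[
\Xi_i\le\psi(\alpha_i,\beta_i)-\theta\bigl(\KL(\alpha_i'|\alpha_i)+\KL(\beta_i'|\beta_i)\bigr)\le\psi^* .
\]
Fix $\xi$ with $0<\xi<\min\{b,(a-b)/2\}$. Call $i$ \emph{good} if $p_i$ is within $\xi$ of $p^+$ or $p^-$ in each coordinate. In that case $p_i$ is within $\xi$ of $p^{\chi_i}$.

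If $i$ is not good, then $\Xi_i\le\psi^*-c_\xi\theta$, where $c_\xi>0$ depends only on $\eps$ and $\xi$. Indeed, if $(\alpha_i,\beta_i)$ is at distance at least $\xi/2$ from both maximisers, then $\psi(\alpha_i,\beta_i)$ is bounded away from $\psi^*$. Otherwise $(\alpha_i,\beta_i)$ lies in a fixed compact subset of $(0,\infty)^2$ and is at distance at least $\xi/2$ from $p_i$. Then the sum of the two divergences is bounded away from $0$.

If $i$ and $j$ are both good, then $\langle p_i,p_j\rangle\ge\langle p^{\chi_i},p^{\chi_j}\rangle-C\xi$. For every other edge, we use $\langle p_i,p_j\rangle\ge0$. This loses at most $3\theta^2(a^2+b^2)$ for each $i$ that is not good, which is less than $c_\xi\theta$ when $\theta$ is small. Hence $\Xi\le\Theta(\chi)+C\xi\theta^2N$. To finish, choose $\xi$ so that $C\xi<\delta/2$.
\end{proof}

\begin{lem}\label{lower:lem}
If $\rho$ is small in terms of $\eps$, $\delta$, and $\theta$, and $k$ is large, then $\mathbf E\log Z\ge r\max\Theta-E$ for every $\Gamma$.
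\end{lem}

\begin{proof}
Fix $\chi$, and write $p^{\chi_i}=(\alpha_i,\beta_i)$. For $v\in Q_i$, let $t_v^+:=\alpha_ir/q$ and $t_v^-:=\beta_ir/q$. Independently label each vertex $v$ with $+$, with $-$, or with nothing, with probabilities $t_v^+$, $t_v^-$, and $1-t_v^+-t_v^-$. Process the vertices in a fixed order. Let $X_v^\pm$ be the number of colours of sign $\pm$ at $v$ that conflict with no earlier choice. If $v$ has label $\pm$ and $X_v^\pm>0$, then give it one of these colours uniformly at random. Otherwise leave $v$ uncoloured.

For each fixed cover, this gives a random pattern. By Jensen's inequality, $\log Z$ is at least the entropy of this pattern plus the expected logarithm of its weight. Given the earlier choices, $v$ is coloured with probability $t:=\sum_\pm t_v^\pm\mathbf 1[X_v^\pm>0]$. Since $-(1-t)\log(1-t)\ge t-t^2$, the choice at $v$ has conditional entropy at least
\[
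\sum_\pm t_v^\pm\,\mathbf 1[X_v^\pm>0]\Bigl(1+\log\frac{X_v^\pm}{t_v^\pm}\Bigr)-t^2 .
\]
The terms $t^2$ total at most $C\rho rN$. So do the expected values of the terms $j_i^2/s$ from~\eqref{weight:eq}. Thus, averaging over both the cover and the process,
\begin{equation}\label{entropy:eq}
\mathbf E\log Z\ge\sum_v\sum_\pm t_v^\pm\,\mathbf E\Bigl[\mathbf 1[X_v^\pm>0]\Bigl(1+\log\frac{X_v^\pm}{t_v^\pm s}\Bigr)\Bigr]-C\rho rN .
\end{equation}

Let $d_v^\pm$ be the number of earlier neighbours of $v$ whose label can conflict with sign $\pm$ at $v$. This is a sum of independent indicators, with mean at most $Cr$. The permutations on the edges from $v$ to earlier vertices are independent of all earlier choices. So $X_v^\pm$ stochastically dominates the number of empty boxes when $d_v^\pm$ balls are thrown into $r$ boxes. Given $d_v^\pm$, that number has mean $r(1-1/r)^{d_v^\pm}$ and variance at most $r$. By Chebyshev's inequality, with probability $1-O(r^{-1/3})$ we have $\log(X_v^\pm/r)\ge-\mathbf Ed_v^\pm/r-o(1)$. On the exceptional event, the expression inside the expectation in~\eqref{entropy:eq} is at least $-C\log r$. So, for $v\in Q_i$ and sign $+$, that expectation is at least
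\[
1+\log(\Lambda/\alpha_i)-\mathbf Ed_v^+/r-o(1),
\]
and similarly for sign $-$.

The sum $\sum_v\sum_\pm t_v^\pm\mathbf Ed_v^\pm$ is the expected number of edges whose labels can conflict. It is at most $r^2\sum_i\alpha_i\beta_i+r^2\theta^2\sum_{ij\in E(\Gamma)}\langle p^{\chi_i},p^{\chi_j}\rangle$. Therefore $\mathbf E\log Z\ge r\Theta(\chi)-C\rho rN-o(rN)$, and the lemma follows.
\end{proof}

\subsection{Bottlenecks and Cuts}

\begin{proof}[Proof of Theorem~\ref{slow:thm}]
Choose $\delta$ small in terms of $\eps$, and then choose $\theta$, $\rho$, and $k_0$, in this order, to satisfy Lemmas~\ref{upper:lem} and~\ref{lower:lem}. Since $n\le kN$, we have $E\ge cn$ for some $c>0$ that depends only on $\eps$.

Let $Y:=r\max\Theta+E-\log Z$. The two lemmas give $\mathbf Ee^{-Y}\le1$ and $\mathbf EY\le2E$. Since $|Y|\le Y+2e^{-Y}$, we get $\mathbf E|Y|\le2E+2\le3E$. So, with probability at least $9/10$,
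\begin{equation}\label{logZ:eq}
|\log Z-r\max\Theta|\le31E .
\end{equation}

(i) There is an absolute constant $c_1>0$ and an infinite family of cubic bipartite graphs in which each set $S$ of at most half the vertices has at least $c_1|S|$ edges leaving it; see, for example, \cite{MSS}. Let $\Gamma$ be a large graph in this family, and let $e_i\in\{1,-1\}$ indicate the side of $i$. For a colouring $\sigma$, let
\[
M(\sigma):=\sum_ie_i\sgn(\alpha_i'-\beta_i').
\]
Suppose that $|M(\sigma)|\le1$. By breaking ties suitably, we find a compatible $\chi$ with $|\sum_ie_i\chi_i|\le1$. The edges counted by $u(\chi)$ are those leaving $\{i:e_i\chi_i=1\}$, so $u(\chi)\ge c_1N/3$. On the other hand, $\min u=0$, since $\Gamma$ is bipartite. Take $\delta\le(a-b)^2c_1/102$. Then $r\Theta(\chi)\le r\max\Theta-34E$. By Lemma~\ref{upper:lem}, Markov's inequality, and~\eqref{logZ:eq}, some cover has
\[
\gamma:=\PP(|M|\le1)\le10e^{-2E}.
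\]
Let $f:=\sgn M$ if $|M|\ge2$, and let $f:=0$ otherwise. Reversing all signs negates $M$, so $\E f=0$ and $\Var f=1-\gamma$. One step changes $M$ by at most $2$. So a step can change $f$ only by $1$, and only by entering or leaving the set where $|M|\le1$. Hence the spectral gap is at most $\gamma/(1-\gamma)$, which is at most $e^{-cn}$ for large $N$.

(ii) There is an absolute constant $c_2>0$ such that it is $\mathsf{NP}$-hard to approximate the maximum cut of an $N$-vertex cubic graph within an additive error $c_2N$~\cite{AK}. The maximum cut of $\Gamma$ is $3N/2-\min u$. Given $\Gamma$, construct the random cover, and suppose that we can approximate its number of colourings within a factor $e^{cn}$. By~\eqref{logZ:eq}, with probability at least $2/3$ we then know $r\max\Theta$ to within $32E$. So we know $\min u$ to within $32\delta N/(a-b)^2$, which is less than $c_2N$ if $\delta$ is small. This implies $\mathsf{NP}\subseteq\mathsf{BPP}$, and hence $\mathsf{NP}=\mathsf{RP}$.
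\end{proof}

\section{Concluding Remarks}

For correspondence colourings, a small diameter and rapid mixing have different thresholds. Whenever $k$ lies between $\Delta+2$ and $(1+1/e-\eps)\Delta$, with $\Delta$ large, any two colourings are joined by a sequence of at most $3n$ recolourings, but random recolouring can need exponential time.

Theorem~\ref{slow:thm} is not a counterexample to the Glauber Dynamics Conjecture for ordinary colourings or for list colourings. Our construction places a bipartite graph of colours over a clique, and a list-assignment cannot do this. What the theorem does show is that the constant in~\cite{Yang} is the limit of every argument that applies equally to covers. A proof for fewer colours must use a property that covers lack, such as the fact that a colour forms a clique over each clique of $G$.

\subsection{Open Problems}

Our results are asymptotic in $\Delta$, and they leave several natural questions.
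\begin{enumerate}
\item What is the smallest $\Delta$ for which some family of $(\Delta+2)$-fold covers mixes slowly? What is the second-order term in the threshold?
\item Does rapid mixing hold under the local hypothesis $|L(v)|\ge(1+1/e+\eps)d(v)+C_\eps$ for all $v$?
\item Can the mixing time in Theorem~\ref{fast:thm} be improved to $O_\eps(n\log n)$, uniformly in $\Delta$?
\item What is the threshold for covers in which each component of $H$ meets each list at most twice? This class includes the colourings of signed graphs.
\end{enumerate}

\end{document}
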